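\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\overline}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Connected escaping sets]{Exponential maps with only repelling cycles have connected escaping sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the escaping set of $f_a(z)=e^z+a$ is connected whenever all periodic points of $f_a$ are repelling. No accessibility of the singular value is assumed. A key step is a landing theorem: if the singular value does not escape, then every repelling periodic point is the landing point of a periodic dynamic ray. Both statements were proposed by Rempe.
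\end{abstract}

\maketitle

\section{Introduction}

The \emph{escaping set} of an exponential map $f=f_a\colon z\mapsto e^z+a$ is
\[ I(f):=\{z\in\C: f^n(z)\to\infty\}. \]
It is a dense subset of the Julia set $J(f)$ and consists of uncountably many curves, the \emph{dynamic rays}, together with some of their endpoints \cite{SZa}. See \cite{BeR} for a survey of escaping sets.

Whether these curves form a connected set depends on the singular value $a$. If $f$ has an attracting or parabolic cycle, then $I(f)$ is well known to be disconnected. In contrast, Rempe \cite{R10} showed that $I(f_0)$ is connected, and Jarque \cite{J} proved the same when $a$ is preperiodic. The most general result known to us is the main theorem of \cite{R11}. It states that $I(f)$ is connected if $a\in I(f)$, or if $a\in J(f)\setminus I(f)$ is accessible by a curve of escaping points and has non-periodic kneading sequence. Accessibility is not known in general, and it was suggested in \cite{R11} that the absence of non-repelling cycles should suffice. We prove this.

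\begin{thm}\label{thm:main}
If all periodic points of $f(z)=e^z+a$ are repelling, then $I(f)$ is a connected subset of $\C$.
\end{thm}

\begin{cor}
Suppose that $f_a$ has no irrationally indifferent cycle. Then $I(f_a)$ is connected if and only if $f_a$ has no attracting or parabolic cycle, that is, if and only if $J(f_a)=\C$.
\end{cor}

\begin{remark}
The parameters excluded in the corollary lie on countably many analytic curves. We do not settle the question for them. It is expected in \cite{R11} that some Siegel parameters have disconnected escaping sets.
\end{remark}

In place of a curve to the singular value, we use pairs of preperiodic rays that land together. To find enough such pairs we need the following theorem.

\begin{thm}\label{thm:landing}
If $a\notin I(f)$, then every repelling periodic point of $f(z)=e^z+a$ is the landing point of a periodic dynamic ray.
\end{thm}

For polynomials with connected Julia set this is a theorem of Douady. For exponential maps it was conjectured in \cite{R06a}, where it is proved up to at most one exceptional cycle, and in full for Siegel and Cremer parameters. It was also known for attracting, parabolic and postsingularly finite maps \cite{SZb}, and whenever the singular orbit is bounded \cite{BL}. For other entire functions see \cite{BR,BF20}. Theorem~\ref{thm:landing} places no bound on the singular orbit.

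Several ideas below have earlier sources. Pulling back fundamental segments of rays is the method of \cite{BL}, and our counting argument is modelled on the Pommerenke--Levin--Yoccoz inequality \cite{H}. Our use of the Goldberg--Milnor theorem \cite{GM}, in the version of \cite{BF15}, follows polynomial theory; compare \cite{K}. Proposition~\ref{prop:void} is a dynamical counterpart of the bounds on parameter wakes in \cite{RS09}. The circle map in Lemma~\ref{lem:continuum} is that of P\'erez-Marco \cite{PM}. The plan of studying closed sets of non-escaping points comes from \cite{J,R11}.

\subsection*{Structure of the article}
Section~\ref{sec:rays} recalls what we need about dynamic rays. Theorem~\ref{thm:landing} is proved in Section~\ref{sec:landing}, in two cases according to the growth of the singular orbit. Section~\ref{sec:pairs} shows that ray pairs separate any two ``directions at infinity'' that carry no ray. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

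\subsection*{Basic notation}
We write $a_n:=f^n(a)$ and $F(t):=e^t-1$. A \emph{continuum} is a non-empty compact connected set. The letters $C$ and $c$ denote positive constants that may change from line to line. We write $x\asymp y$ if $c\le x/y\le C$.

\section{Dynamic rays of exponential maps}\label{sec:rays}

Throughout Sections~\ref{sec:rays}--\ref{sec:pairs} we assume that $a\notin I(f)$.

An \emph{address} is a sequence $s=s_0s_1\dots$ of integers. Addresses are ordered lexicographically, and $\sigma$ is the shift. For a finite word $w$, we write $ws$ for the concatenation and $w^\infty$ for $www\dots$. An address is \emph{exponentially bounded} if there is $X$ with $|s_j|\le F^j(X)$ for all $j$.

On $\{\re(z-a)>0\}$ define $L_k(z):=\operatorname{Log}(z-a)+2\pi ik$. Then $|\im L_k-2\pi k|<\pi/2$, and $|L_k'|\le1/2$ where $\re(z-a)\ge2$. Far to the right, the branches of $f^{-n}$ are exactly the maps $L_w:=L_{w_0}\circ\dots\circ L_{w_{n-1}}$, where $w$ is a word of length $n$. Fix $\tau_*\ge|a|+3$ so large that
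\begin{equation}\label{eq:basic}
t\ge\tau_*,\quad |z-F(t)|\le e^t/10\quad\Longrightarrow\quad |L_k(z)-t-2\pi ik|<1/2 .
\end{equation}

\begin{prop}[\cite{SZa}; see also \cite{R06b}]\label{prop:rays}
To each exponentially bounded address $s$ belongs an injective curve $g_s\colon(t_s,\infty)\to I(f)$, the \emph{ray} at address $s$. Here $t_s\ge0$, and $t_s=0$ if $s$ is bounded. The following hold.
\begin{enumerate}
\item[(a)] The rays are pairwise disjoint, and their vertical order at $+\infty$ is the order of their addresses. We have $f(g_s(t))=g_{\sigma s}(F(t))$, and $f^{-1}(g_s)$ is the union of the rays $g_{ks}$, $k\in\Z$. Every escaping point lies on a ray or is the landing point of a ray.
\item[(b)] Let $\tau\ge\tau_*$ and $|s_j|\le F^j(\tau)/100$ for all $j\ge1$. Then $t_s\le\tau$, and $|g_s(t)-t-2\pi is_0|<1$ for all $t\ge\tau$ in the domain of $g_s$.
\item[(c)] If $s$ and $s'$ are as in (b) and $s_j=s'_j$ for $j\le n$, then $|g_s(t)-g_{s'}(t)|\le2^{1-n}$ for $t>\tau$. Among uniformly bounded addresses, $g_s$ depends continuously on $s$, locally uniformly on $(0,\infty)$.
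\end{enumerate}
\end{prop}

For large $t$, the point $g_s(t)$ is the limit of $L_{s_0\dots s_{n-1}}(F^n(t)+2\pi is_n)$, and the rest of the ray is obtained by pulling back. So the constants in (b) and (c) come from \eqref{eq:basic} and the contraction of the maps $L_k$. A ray \emph{lands} at $z$ if $g_s(t)\to z$ as $t\to t_s$.

\begin{thm}[{\cite[Theorem 1]{R06a}}]\label{thm:raysland}
Every periodic ray lands at a repelling or parabolic periodic point.
\end{thm}

\begin{thm}[{\cite[Theorem C]{BF15}}]\label{thm:BF}
Suppose that $f$ has no parabolic cycle, and let $p\ge1$. Remove from $\C$ all rays fixed by $f^p$ and their landing points. Then each remaining component contains a fixed point of $f^p$ at which no ray fixed by $f^p$ lands.
\end{thm}

\subsection*{Inverse branches}
Let $H$ be a right half-plane containing none of $a_0,\dots,a_{i-1}$, where $i\ge1$. Every component $T$ of $f^{-i}(H)$ is mapped conformally onto $H$. We call $T$ a \emph{tract of level $i$}. Since $f$ is injective on $T$, it contains no disc of radius greater than $\pi$. Koebe's theorem therefore gives
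\begin{equation}\label{eq:tract}
\diam E\le2\pi\diam_H f^i(E)\qquad\text{for }E\subset T,
\end{equation}
where $\diam_H$ is the hyperbolic diameter in $H$.

We also use the following standard fact.

\begin{lem}\label{lem:shrink}
Suppose that $J(f)=\C$. Let $\varphi_i$ be branches of $f^{-n_i}$ on a domain, with $n_i\to\infty$. Then $(\varphi_i)$ is normal and all its limit functions are constant.
\end{lem}
\begin{proof}
Locally the $\varphi_i$ omit a cycle of period at least two, so they form a normal family. A non-constant limit would make a subsequence of the iterates of $f$ bounded on some disc. This is impossible in the Julia set.
\end{proof}

\section{Rays landing at repelling periodic points}\label{sec:landing}

Fix a constant $M_*\ge1$ and set
\[ M_n:=\max(M_*,|a_0|,\dots,|a_n|),\qquad \ell_n:=\log M_n . \]
We say that the singular orbit \emph{grows slowly} if $\ell_n\le n^{1/5}$ for infinitely many $n$. This does not depend on $M_*$.

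\begin{prop}\label{prop:slow}
If the singular orbit grows slowly, then every repelling periodic point $\alpha$ is the landing point of a periodic ray.
\end{prop}

The idea is to pull back a ray towards $\alpha$. The resulting ray crosses many fundamental annuli around $\alpha$, so many of the tracts it meets are thick. There is no room for these to be all different, and a repetition produces the periodic ray.

\begin{proof}
Let $h=f^k$ fix $\alpha$, with multiplier $\lambda$, and let $G$ be the local branch of $h^{-1}$ fixing $\alpha$. Choose a disc $D_0$ centred at $\alpha$ on which $|G(z)-\alpha|\le\mu|z-\alpha|$ for some $\mu<1$. By linearisation we may assume that
\[ |(G^d)'(z)|\asymp|\lambda|^{-d},\qquad |G^d(z)-\alpha|\asymp|\lambda|^{-d}|z-\alpha| \]
on $D_0$, uniformly in $d$. Let $D$ be a concentric disc, smaller by a sufficiently large absolute factor. As $\alpha\in J(f)$, there is a point $x=g_{r^0}(t_0)\in D$ with $r^0$ bounded.

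Now let $n$ be large with $\ell_n\le n^{1/5}$. Constants will not depend on $n$. Put
\[ \tau:=n^{1/5}+3,\qquad H:=\{\re z>\tau-2\}. \]
For $j<n$ we have $\re a_j=\log|a_{j+1}-a|<\tau-2$. Hence the tracts of levels $1,\dots,n$ over $H$ are defined. Call an address \emph{tame} if all its entries have modulus at most $\tau^7$. If $\sigma s$ is tame, then Proposition~\ref{prop:rays}(b) applies to $s$ and all its shifts. For such $s$ and $1\le i\le n$, consider the arc
\[ e_i(s):=g_s\bigl([F^{-i}(\tau),F^{1-i}(\tau)]\bigr). \]
It lies in a tract $T_i(s)$ of level $i$, which contains $g_s(t)$ for all $t\ge F^{-i}(\tau)$. The inverse of $f^i|_{T_i(s)}$ agrees with $L_{s_0\dots s_{i-1}}$ far to the right. So $T_i(s)$ and the word $s_0\dots s_{i-1}$ determine each other.

Cutting $[\tau,F(\tau)]$ at the points $\tau-2+2^l$ divides $e_i(s)$ into at most $2\tau$ \emph{short arcs}, whose hyperbolic diameters in $T_i(s)$ are bounded by an absolute constant. By \eqref{eq:tract}, $\diam e_i(s)\le C\tau$.

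Let $m:=\lfloor n/(2k)\rfloor$. Then $G^m(x)=g_r(t_1)$, where $\sigma^{km}r=r^0$ and $t_1=F^{-km}(t_0)$. For large $n$ we have $t_0<\tau\le F^n(t_1)$.

\step{Step 1: $r$ is tame.}
Let $l<km$ and assume inductively that $\sigma^{l+1}r$ is tame. The part of $g_{\sigma^lr}$ between the parameters $F^l(t_1)$ and $\tau$ is covered by $n$ arcs $e_i(\sigma^lr)$. So its diameter is at most $Cn\tau\le C\tau^6$. One of its ends lies in the bounded set $\bigcup_{j<k}f^j(D)$, and the other is within distance $1$ of $\tau+2\pi ir_l$. Thus $|r_l|\le\tau^7$.

\step{Step 2: many tracts are thick.}
No tract contains $\alpha$. For $z\in T_i(r)$ put
\[ \varepsilon_i(z):=\dist(z,\partial T_i(r))/|z-\alpha|\le1 . \]
Apply Koebe's theorem to the univalent function $\log(z-\alpha)$ on $T_i(r)$. It shows that $\log|z-\alpha|$ oscillates by at most $C\varepsilon_i(z')$ on a short arc containing $z'$. Hence it oscillates by at most $C\tau$ on $e_i(r)$.

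Follow $g_r$ from $g_r(t_1)$ until it first leaves $D$. On the way, $\log|z-\alpha|$ increases by at least $m\log(1/\mu)\ge cn$. Discard the first and last of the arcs $e_i(r)$ that are met. We are left with at most $n$ consecutive levels $i$ such that $e_i(r)\subset D$, and their oscillations sum to at least $cn$. At least $cn/\tau\ge c\tau^4$ of these levels have oscillation at least $c$. For each such level there is $z_i\in e_i(r)$ with $\varepsilon_i(z_i)\ge c/\tau$.

\step{Step 3: a tract repeats.}
Let $d_i$ be maximal with $z_i\in G^{d_i}(D)$. Put
\[ \zeta_i:=h^{d_i}(z_i)\in D\setminus G(D),\qquad j_i:=i-kd_i . \]
We have $j_i\ge1$, since $f^i(z_i)\in H$ while the first $kd_i$ iterates of $z_i$ lie in a fixed bounded set. So $\widetilde T_i:=h^{d_i}(T_i(r))$ is a tract of level $j_i$. As $|(h^{d_i})'(z_i)|\asymp1/|z_i-\alpha|$, Koebe's theorem gives
\[ \delta_i:=\dist(\zeta_i,\partial\widetilde T_i)\asymp\varepsilon_i(z_i). \]
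In particular $c_0/\tau\le\delta_i\le\pi$ for some constant $c_0$.

Cover $D$ by a grid of squares of diameter $c_0/(10\tau)$. Sort our levels by the square containing $\zeta_i$, the dyadic interval containing $\delta_i$, and the parity of $j_i$. There are $O(\tau^2\log\tau)$ classes, so two levels $i>i'$ fall into the same class.

We claim that $j_i=j_{i'}$. Let $j$ be the smaller of the two numbers, and let $\zeta$ be the corresponding point. The disc $\Delta$ of radius $\min(\delta_i,\delta_{i'})/2$ around $\zeta$ lies in both $\widetilde T_i$ and $\widetilde T_{i'}$. By Koebe's theorem, $f^j(\Delta)$ contains a disc of radius $c$ around $f^j(\zeta)$, and $\re f^j(\zeta)>\tau-1$. So $f^{j+1}(\Delta)$ contains a disc of radius $ce^\tau>\pi$, and $f^{j+2}$ is not injective on $\Delta$. Hence $|j_i-j_{i'}|\le1$, and the claim follows by parity.

Thus $q:=i-i'=k\nu$, where $\nu:=d_i-d_{i'}$. Apply $G^{d_{i'}}$ to the square containing $\zeta_i$ and $\zeta_{i'}$. We see that $f^q(z_i)$ and $z_{i'}$ lie in the same component $U$ of $T_{i'}(r)\cap D_0$. It follows that $f^q(T_i(r))=T_{i'}(r)$. The inverse $\varphi$ of this conformal map agrees with $G^\nu$ at $f^q(z_i)$, and therefore on $U$.

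\step{Step 4: the periodic ray.}
We have shown that $T_{i'}(\sigma^qr)=T_{i'}(r)$, so $r_{l+q}=r_l$ for $l<i'$. Hence the tame address $s:=(r_0\dots r_{q-1})^\infty$ satisfies $s_l=r_l$ for all $l<i$.

Let $i'\le j<i$. Then $T_j(s)=T_j(r)$ and $s_j=r_j$. By Proposition~\ref{prop:rays}(b), corresponding points of $e_j(s)$ and $e_j(r)$ have bounded hyperbolic distance in this tract. Recall that $e_j(r)\subset D$ and that $\alpha$ is not in the tract. By Koebe's theorem and the choice of $D$, the geodesics joining corresponding points lie in $D_0$.

So, with $u:=F^{1-i}(\tau)$, the arc $A:=g_s([u,F^q(u)])$ lies in $D_0$, and $g_s(F^q(u))\in U$. Also $g_s(u)\in T_i(s)=T_i(r)$. Therefore
\[ g_s(u)=\varphi\bigl(g_s(F^q(u))\bigr)=G^\nu\bigl(g_s(F^q(u))\bigr). \]
By uniqueness of lifts, the arcs $G^{l\nu}(A)$, $l\ge0$, are consecutive pieces of $g_s$. They converge to $\alpha$, so $g_s$ lands at $\alpha$.
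\end{proof}

\begin{prop}\label{prop:fast}
If the singular orbit does not grow slowly, then $a$ is the landing point of a ray with unbounded address.
\end{prop}
\begin{proof}
The constants in this proof depend only on $a$. Choose $M_*$ large compared with them, and so large that $n\le\ell_n^5$ for all $n\ge0$.

Call $m\ge1$ a \emph{record} if $|a_m|\ge(1+m^{-2})M_{m-1}$. The orbit is unbounded and $\prod(1+m^{-2})<4$, so there are infinitely many records. If $m$ is the first record after $j$, then
\begin{equation}\label{eq:next}
M_{m-1}\le4M_j\qquad\text{and}\qquad m\le2\ell_j^5 .
\end{equation}
For a record $m$ we have $M_m=|a_m|$ and $M_m-M_{m-1}\ge M_m/(2m^2)$. Put $\rho_m:=\log(M_{m-1}+|a|)$. Using $m\le\ell_m^5$, we get
\begin{equation}\label{eq:margin}
\re a_l\le\rho_m\quad(l\le m-2),\qquad \log(M_m-2\ell_m^7-|a|)\ge\rho_m+\frac1{4m^2}.
\end{equation}
Finally, set $\tau_j:=\ell_{j+1}+5$. Then $\re a_l<\tau_j-2$ for $l\le j$, and $\tau_{j+1}\le F(\tau_j)$.

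Let $n+1$ be a record. Define $\Gamma_n(t):=t+i\im a_n$ for $t\ge t_n:=\re a_n$. By \eqref{eq:margin}, this half-line avoids $a_0,\dots,a_{n-1}$. So we can pull it back to curves $\Gamma_j\colon[t_j,\infty)\to\C$, $0\le j<n$, with
\[ t_j=F^{j-n}(t_n)<\tau_j,\qquad\Gamma_j(t_j)=a_j,\qquad f(\Gamma_j(t))=\Gamma_{j+1}(F(t)). \]
We claim that there are real numbers $y_j$, with $y_j=2\pi s_j\in2\pi\Z$ for $j<n$, such that
\begin{enumerate}
\item[(i)] $|\Gamma_j(t)-t-iy_j|<1$ for $t\ge\tau_j$;
\item[(ii)] $\diam\Gamma_j([t_j,\tau_j])\le\ell_j^7$.
\end{enumerate}
Together these give $|y_j|\le2M_j$. The claim holds for $j=n$, since $\tau_n-t_n\le6$. Assume it for all indices greater than $j$. For $t\ge\tau_j$ we have
\[ |\Gamma_{j+1}(F(t))-F(t)|\le1+2M_{j+1}\le e^t/10, \]
so (i) follows from \eqref{eq:basic}.

For (ii), let $m\le n+1$ be the first record after $j$, and put $P:=\Gamma_{m-1}([t_{m-1},\tau_{m-1}])$. We first show that
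\begin{equation}\label{eq:P}
\diam P\le C\qquad\text{and}\qquad\re z\ge\rho_m+1/(4m^2)\quad\text{on }P .
\end{equation}
For $m=n+1$ this follows from \eqref{eq:margin}. For $m\le n$, properties (i) and (ii) give $|\Gamma_m|\ge M_m-2\ell_m^7$ and $\re\Gamma_m\ge-\ell_m^7$. In particular $\Gamma_m-a$ avoids the negative real axis. They also give $|\Gamma_m(t)|\le CM_m$ for $t\le F(\tau_{m-1})$. Taking logarithms and using \eqref{eq:margin} yields \eqref{eq:P}.

By \eqref{eq:next} and \eqref{eq:P}, the hyperbolic diameter of $P$ in $\{\re z>\rho_m\}$ is at most $C\ell_j$. For $j<i<m$, put $Q_i:=\Gamma_i([\tau_i,F(\tau_{i-1})])$. By (i), its hyperbolic diameter in $\{\re z>\tau_i-2\}$ is at most $C\tau_{i-1}\le C\ell_j$. The curve $\Gamma_j([t_j,\tau_j])$ consists of a pullback of $P$ under $f^{m-1-j}$ and of pullbacks of the $Q_i$ under $f^{i-j}$. By \eqref{eq:tract}, its diameter is at most $Cm\ell_j\le C\ell_j^6\le\ell_j^7$. This proves the claim.

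For a record $m\le n$, the disc of radius $M_m/(2m^2)$ around $a_m$ avoids $a_0,\dots,a_{m-1}$. On it there is a branch of $f^{-m}$ taking $a_m$ to $a$, and its image contains no disc of radius greater than $\pi$. By (ii) and Koebe's theorem,
\begin{equation}\label{eq:eta}
|\Gamma_0(t)-a|\le\eta_m:=Cm^2\ell_m^7/M_m\qquad\text{for }t_0\le t\le F^{-m}(\tau_m).
\end{equation}
Note that $\eta_m\to0$ as $m\to\infty$.

Next, $F^{-j}(\tau_j)\to0$. Indeed, as $a\notin I(f)$, there are a constant $K$ and infinitely many $l$ such that $|a_j|+6\le F^{j-l}(K)$ for all $j\ge l$. Since $\tau_j\le M_j+6$, it follows that $\limsup_jF^{-j}(\tau_j)\le F^{-l}(K)$ for each such $l$.

Now let $n\to\infty$ along a subsequence on which each $s_j$ is eventually constant. This defines an address $s$ with $|s_j|\le M_j/\pi$. Proposition~\ref{prop:rays}(b) applies to $\sigma^js$ with $\tau=\tau_j$, so $t_s=0$. By (i) and the contraction of the $L_k$, we have $\Gamma_j\to g_{\sigma^js}$ uniformly on $(\tau_j,\infty)$. Pulling back, $\Gamma_0\to g_s$ locally uniformly on $(0,\infty)$. By \eqref{eq:eta}, $g_s$ lands at $a$.

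Suppose that $s$ were bounded. Then (i) and (ii) give $|\im a_j|\le\ell_j^7+C$ and $\re a_j\ge-\ell_j^7$. So every large record $m$ satisfies $\re a_m\ge M_m/2$, and then $m+1$ is a record too. Hence $a\in I(f)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:landing}]
By the two propositions, we may assume that the singular orbit is unbounded and that $g_s$ lands at $a$, where $s$ is unbounded. The curves $\gamma_j:=g_{\sigma^js}\cup\{a_j\}$ are pairwise disjoint and contain no periodic points. The set $f^{-1}(\gamma_0)$ cuts the plane into strips $S_l$, where $S_l$ lies between $g_{ls}$ and $g_{(l+1)s}$. Each $\gamma_j$ lies in the strip with index $s_j$ or $s_j-1$.

Let $\alpha$ be a repelling point of period $k$, and let $f^i(\alpha)\in S_{u_i}$. Choose $N\ge k$ such that $\gamma_N$ lies in none of the strips $S_{u_i}$. The domain $\Omega:=\C\setminus(\gamma_0\cup\dots\cup\gamma_N)$ is simply connected. Let $G$ be the branch of $f^{-k}$ on $\Omega$ that fixes $\alpha$.

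For $0\le i<k$, the set $f^{i+1}(G(\Omega))$ avoids $\gamma_0$, so $f^i(G(\Omega))\subset S_{u_i}$. Thus $f^i(G(\Omega))$ avoids $\gamma_N$, and $G(\Omega)$ avoids $\gamma_j$ for $N-k<j\le N$. It also avoids $\gamma_j$ for $j\le N-k$, because $f^k(\gamma_j)=\gamma_{j+k}$. Hence $G(\Omega)\subset\Omega$, and $G^\nu\to\alpha$ locally uniformly on $\Omega$.

Every ray with bounded address lies in $\Omega$, and $G$ acts on its address by prefixing $k$ entries. The preimage of $g_y$ in $S_l$ is $g_{ly}$ if $y>s$ and $g_{(l+1)y}$ if $y<s$. So the new entries are bounded by $K:=1+\max|u_i|$. As $s$ is unbounded, there is $N'$ such that the first $N'$ entries of an address bounded by $K$ decide whether it is larger than $s$. These entries therefore also determine the word prefixed by $G$.

Apply $G$ repeatedly to the ray at address $0^\infty$. The first $N'$ entries of the resulting addresses take finitely many values, so they eventually repeat with some period $q$. Let $w$ be the word prefixed during one such period. Then $G^q$ maps $g_{w^\infty}$ to itself. A compact fundamental segment of this ray converges to $\alpha$ under iteration of $G^q$, so the ray lands at $\alpha$.
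\end{proof}

\section{Separation by ray pairs}\label{sec:pairs}

In this section we also assume that $a$ is not preperiodic and that all periodic points are repelling. Then $J(f)=\C$ by \cite{EL}. By Theorem~\ref{thm:raysland} and pulling back, all preperiodic rays land. (Here ``preperiodic'' includes ``periodic''.)

\subsection*{Sectors}
As in \cite{RS08}, we complete the ordered set of addresses to a circle $\Sb$ by adding the \emph{intermediate addresses}. These are the symbol $\infty$ and the finite strings $s_0\dots s_{n-1}\infty$ with $s_0,\dots,s_{n-2}\in\Z$ and $s_{n-1}\in\Z+\frac12$. The shift $\sigma\colon\Sb\setminus\{\infty\}\to\Sb$ is an orientation-preserving covering, whose deck transformations add an integer to the first entry.

An element of $\Sb$ is \emph{void} if it is not the address of a ray, that is, if it is intermediate or not exponentially bounded. We extend $f$ to the disjoint union $\C\sqcup\Sb$ by setting $f=\sigma$ on $\Sb\setminus\{\infty\}$ and $f(\infty):=a$.

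A \emph{ray pair} consists of two distinct preperiodic rays and their common landing point, which is called a \emph{vertex}. Since $f$ is locally injective and omits only $a$, images of ray pairs are ray pairs, and their preimages are disjoint unions of ray pairs. All preperiodic rays landing at a periodic vertex are periodic with the same period, since $f$ preserves their cyclic order. Ray pairs with different vertices are disjoint.

A ray pair cuts $\C$ into two domains, and its addresses cut $\Sb$ into two open arcs. A \emph{sector} is one of these domains together with the corresponding arc. So a ray lies in a sector if and only if its address does. A sector is \emph{inner} if it does not contain $\infty\in\Sb$; equivalently, the real parts in its domain are bounded from below.

\begin{lem}\label{lem:lift}
If a sector $W$ does not contain $a$, then $f^{-1}(W)$ consists of inner sectors with disjoint closures, called the \emph{lifts} of $W$. The closure of each lift is mapped bijectively onto that of $W$. Every inner sector is a lift.
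\end{lem}
\begin{proof}
The branches of $\log(z-a)$ are defined on the closure of the domain of $W$, and their real parts are bounded from below. This gives the first two claims. The boundary of an inner sector $W'$ maps to a ray pair. So it bounds a lift of that side of this pair which omits $a$, and this lift must be $W'$.
\end{proof}

In particular, two addresses in an inner sector have first entries differing by at most $1$.

A point of $\C\sqcup\Sb$ is \emph{generic} if it neither lies on a ray pair nor is an address of one. The point $a$ and all void addresses are generic, and $f$ preserves genericity. For generic points, write $u\sim v$ if no ray pair separates $u$ from $v$. This is an equivalence relation, and Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:equiv}
u\sim v\ \Longrightarrow\ f(u)\sim f(v),\qquad\qquad f(u)\sim a\iff u\sim\infty .
\end{equation}
A generic point $u$ is \emph{adjacent} to a vertex $\beta$ if no ray pair with another vertex separates $u$ from $\beta$.

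\begin{lem}\label{lem:adjacent}
Let $u$ be adjacent to $\beta$. Then $f(u)$ is adjacent to $f(\beta)$. If $u$ lies in a sector $S$ with vertex $\beta$, then $f(u)$ lies in the sector $S'$ with vertex $f(\beta)$ onto which $f$ maps $S$ near $\beta$. If $f^n$ fixes the rays landing at $\beta$, then $f^n(u)\sim u$.
\end{lem}
\begin{proof}
Suppose that a ray pair separates $f(u)$ from $f(\beta)$. Then a lift of its side omitting $a$ separates $u$ from $\beta$, a contradiction.

If $a\notin S'$, then $S$ is a lift of $S'$, so $f(u)\in S'$. Otherwise, let $W$ be the sector opposite to $S'$. The lift of $W$ with vertex $\beta$ is opposite to $S$, and $u$ lies in no other lift of $W$ by adjacency. So again $f(u)\in S'$.

Under the last assumption, $u$ and $f^n(u)$ are both adjacent to $\beta$ and lie in the same sectors with vertex $\beta$. So they are equivalent.
\end{proof}

\begin{lem}\label{lem:cycle}
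Let $u$ be generic with $f^n(u)\sim u$, and suppose that $f^i(u)\not\sim a$ for all $i\ge0$. Then there are a domain $\Pi$ and a branch $\varphi\colon\Pi\to\Pi$ of $f^{-n}$ that maps $g_{\sigma^nv}$ to $g_v$ for every non-void address $v\sim u$. Furthermore, $u$ is adjacent to at most one periodic vertex.
\end{lem}
\begin{proof}
Choose finitely many ray pairs, with forward invariant union $\mathcal G$, that separate $a$ from each of $u,\dots,f^n(u)$. Let $\Pi_i$ be the component of $\C\setminus\mathcal G$ that lies in every sector containing $f^i(u)$ with boundary in $\mathcal G$. Then $\Pi_n=\Pi_0=:\Pi$.

For $0\le i<n$, one of these sectors contains $\Pi_{i+1}$ but not $a$. Let $W_i$ be its lift containing $f^i(u)$. The inverse of $f|_{W_i}$ maps $\Pi_{i+1}$ to a connected set disjoint from $\mathcal G$, hence into $\Pi_i$. Let $\varphi$ be the composition of these inverses. The first claim follows because $W_i$ contains all points equivalent to $f^i(u)$.

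For the second claim, replace $n$ by a multiple so that $f^n$ fixes two given periodic vertices adjacent to $u$. Let $\beta$ be one of them. Then $\beta\in\cl\Pi$ and $f^i(\beta)\in\cl{W_i}$, so $\varphi$ extends continuously to $\beta$ and fixes it. As $\beta$ is repelling, $\varphi^j\to\beta$ on an open subset of $\Pi$. By Lemma~\ref{lem:shrink}, the two vertices coincide.
\end{proof}

\subsection*{The class of the singular value}
The next proposition is the only place where Theorem~\ref{thm:landing} is used.

\begin{prop}\label{prop:aperiodic}
We have $a_p\not\sim a$ for all $p\ge1$. Equivalently, every $a_j$ lies in an inner sector.
\end{prop}
\begin{proof}
Suppose that $p\ge1$ is minimal with $a_p\sim a$, and put $h:=f^p$. By \eqref{eq:equiv}, the points $a_0,\dots,a_{p-1}$ are pairwise inequivalent, every $a_j$ is equivalent to one of them, and $a_{p-1}\sim\infty$.

Call a sector \emph{empty} if it contains no $a_j$. An empty sector is inner, and its lifts are empty. So its preimage under $h$ consists of inner sectors, each mapped onto it conformally and preserving the order of addresses.

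For $p>1$, let $\mathcal V$ be the set of sectors that contain $a$ but none of $a_1,\dots,a_{p-1}$. These sectors are inner.

\step{Step 1: if $p>1$, then $\mathcal V\neq\emptyset$.}
Take a sector containing the least possible positive number of the points $a_0,\dots,a_{p-1}$. If it contained two of them, a ray pair separating these would cut off a smaller sector containing just one of the two. So it contains exactly one, say $a_j$. If $j>0$, then its lift containing $a_{j-1}$ has the same property. After $j$ such steps we reach a member of $\mathcal V$.

\step{Step 2: every $V\in\mathcal V$ contains a member of $\mathcal V$ whose boundary rays are fixed by $h$.}
Let $\mathcal G:=\bigcup_{i\ge0}h^i(\partial V)$, a finite union of ray pairs. Let $\Pi_0$ and $\Pi_1$ be the components of $\C\setminus\mathcal G$ and $\C\setminus h^{-1}(\mathcal G)$ that contain $a$. Then $\Pi_1\subset\Pi_0\subset V$ and $h(\Pi_1)\subset\Pi_0$. For $i=0,1$, exactly one ray pair in $\partial\Pi_i$ bounds an inner sector $V_i\supset\Pi_i$, and $V_1\subset V_0\subset V$.

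The ray pair $h(\partial V_1)$ lies in $\partial\Pi_0$. If it differed from $\partial V_0$, then its side opposite to $\Pi_0$ would be empty. The side of $\partial V_1$ opposite to $\Pi_1$ would then be inner, which is false. So $h$ maps $\partial V_1$ to $\partial V_0$, and the inner sides correspond.

Suppose first that $V_0$ and $V_1$ have the same vertex. Then $h$ fixes this vertex and permutes the rays of $\mathcal G$ landing there. So $\mathcal G$ and $h^{-1}(\mathcal G)$ have the same rays at this point. Hence $V_0=V_1$, and this sector is as required.

Otherwise, the closed strip between $\partial V_0$ and $\partial V_1$ contains no $a_j$. On it there is a branch $\varphi$ of $h^{-1}$ with $\varphi(\partial V_0)=\partial V_1$. The image is the strip between $\partial V_1$ and the boundary of an inner sector $V_2$ with $\cl{V_2}\subset V_1$. This image does not contain $a$, so $a\in V_2$. Continuing, we obtain nested sectors $V_i\ni a$ and extend $\varphi$ to a self-map of the domain $O:=\bigcup_i(V_0\setminus\cl{V_i})$, with $\varphi(\partial V_i)=\partial V_{i+1}$.

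Let $x_i<y_i$ be the addresses of $\partial V_i$. Far to the right, between $g_{x_i}$ and $g_{x_{i+1}}$, the branch $\varphi$ is given by a single map $L_w$. Hence $x_{i+1}=wx_i$ for all $i$, with a fixed word $w$ of length $p$. Likewise $y_{i+1}=w'y_i$. If $w=w'$, then the pairs $(\sigma^jx_1,\sigma^jy_1)$, $0\le j\le p$, would bound inner sectors, each mapped onto the next. The last is $V_0$, which contains $a$, contrary to Lemma~\ref{lem:lift}. So $x_i$ and $y_i$ converge to distinct addresses $r=w^\infty$ and $r'=(w')^\infty$.

Let $\beta$ be the landing point of $g_r$. Let $G$ be the branch of $h^{-1}$ fixing $\beta$, defined on a small disc $\Delta$ around $\beta$ on which it contracts. Choose $t>0$ with $g_r((0,F^p(t)])\subset\Delta$. By Proposition~\ref{prop:rays}(c), for all large $i$ the arc $A_i:=g_{x_i}([t,F^p(t)])$ lies in $\Delta$, and both $G$ and $\varphi$ map its endpoint $g_{x_i}(F^p(t))$ to $g_{x_{i+1}}(t)\in A_{i+1}$.

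By induction on $j$, it follows that $\varphi^j=G^j$ on all these arcs: the two branches agree at that endpoint, and the arc is connected. So $\varphi^j\to\beta$ at some points of $O$. The same holds for the landing point of $g_{r'}$. By Lemma~\ref{lem:shrink}, $g_r$ and $g_{r'}$ land together.

They bound an inner sector $V^*\subset V$. If $V^*$ were empty, then $h$ would map it conformally onto itself, which contradicts $J(f)=\C$. So $V^*\in\mathcal V$.

\step{Step 3: the contradiction.}
By Theorem~\ref{thm:BF}, there is a fixed point $\alpha$ of $h$ at which no ray fixed by $h$ lands, and which no pair of such rays separates from $a$. By Theorem~\ref{thm:landing}, a periodic ray lands at $\alpha$. Its orbit under $h$ is a cycle of at least two rays, so $\alpha$ is a vertex.

We claim that $a$ is adjacent to $\alpha$. Otherwise there are opposite sectors $D\ni\alpha$ and $V\ni a$. If $D$ were empty, then $h$ would preserve the order of the addresses in our cycle, and so fix them. Hence $p>1$, and $D$ contains some $a_j$ with $0<j<p$.

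Take $V^*\in\mathcal V$ bounded by rays fixed by $h$. Then $\alpha\in V^*$. The rays of $\partial V$ separate $a$ from $\alpha$, so they are not fixed by $h$, and $\partial V$ is disjoint from $\partial V^*$. It follows that $\partial V\subset V^*$. Since $a_j\in D\setminus V^*$, we get $V\subset V^*$, and so $V\in\mathcal V$. Step~2, applied to $V$, now gives a pair of rays fixed by $h$ that separates $a$ from $\alpha$. This contradiction proves the claim.

Our cycle of rays divides the plane into sectors, and $h$ permutes these near $\alpha$ without fixing any. By Lemma~\ref{lem:adjacent}, $a$ and $a_p$ lie in different ones. This contradicts $a_p\sim a$.
\end{proof}

\begin{prop}\label{prop:void}
No void address is equivalent to $a$.
\end{prop}
\begin{proof}
Suppose that $s\sim a$ is void. By Proposition~\ref{prop:aperiodic}, no iterate of $s$ equals $\infty$. So $s$ is an infinite address that is not exponentially bounded.

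Choose $X\ge|s_0|$ large compared with $|a|$. Let $m\ge1$ be minimal with $|s_m|>F^m(X)$, and put $n:=m+1$. For one choice of $b\in\{s_m-1,s_m\}$, the words
\[ B^-:=s_0\dots s_{m-1}b\quad\text{and}\quad B^+:=s_0\dots s_{m-1}(b+1)\qquad\text{satisfy}\qquad B^-s<s<B^+s . \]
Neither $b$ nor $b+1$ occurs among $s_0,\dots,s_{m-1}$. Let $\mathcal C$ be the compact set of infinite concatenations of $B^-$ and $B^+$.

\step{Step 1: no two rays with addresses in $\mathcal C$ land together.}
Let $z\in H:=\{\re z>X-2\}$ and $k\in\{b,b+1\}$. Then $\re(L_k(z)-a)\ge2$ and $|L_k(z)-a|\ge F^m(X)+1$. The next $m$ inverse branches therefore produce points with real parts at least $F^{m-1}(X)-1,\dots,X-1$, in this order. So $L_{B^-}$ and $L_{B^+}$ are contractions of $H$ into itself.

For $y\in\mathcal C$ and $t$ large, uniformly in $y$, we have $g_y(t)\in H$ and
\[ g_{B^\pm y}(F^{-n}(t))=L_{B^\pm}(g_y(t)). \]
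By pulling back inductively, both statements extend to all $t>0$. Consequently
\begin{equation}\label{eq:strip}
|\im f^j(z)-2\pi y_j|\le\pi/2\qquad\text{for }y\in\mathcal C,\ z\in\cl{g_y},\ j\ge0,
\end{equation}
and Step~1 follows.

\step{Step 2: an invariant subset of $\mathcal C$ lies in one equivalence class.}
Define $\theta\colon\mathcal C\to\mathcal C$ by $\theta(x):=B^-x$ if $x>s$, and $\theta(x):=B^+x$ if $x<s$. This map is continuous, since $s\notin\mathcal C$. So $\Lambda:=\bigcap_i\theta^i(\mathcal C)$ is non-empty, and $\theta(\Lambda)=\Lambda=\sigma^n(\Lambda)$. Also $\Lambda\subset Y:=(B^-s,B^+s)$.

The shift maps each interval $\mathcal S_k:=(ks,(k+1)s)$ bijectively onto $\Sb\setminus\{s\}$. By \eqref{eq:equiv} we have $ks\sim\infty$, so the closed arc of any inner sector lies in a single $\mathcal S_k$.

For $1\le j\le m$ we have $s\notin\sigma^j(Y)$, because $s_{m-j}\notin\{b,b+1\}$. Thus, for $0\le j\le m$, the interval $\sigma^j(Y)$ lies in a single $\mathcal S_{u_j}$, and $\sigma^m(Y)=\mathcal S_b$. Conversely, an address that visits $\mathcal S_{u_0},\dots,\mathcal S_{u_m}$ in turn lies in $Y$. So all points of $\Lambda$ have the itinerary $(u_0\dots u_m)^\infty$, and all infinite addresses with this itinerary belong to $\mathcal C$.

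Suppose that a ray pair has an address in $\Lambda$, or separates two points of $\Lambda$. Then its inner closed arc meets $\Lambda$, and so lies in $\mathcal S_{u_0}$. As $\sigma$ is injective on $\mathcal S_{u_0}$, the image pair is related to $\sigma(\Lambda)$ in the same way. By induction, both addresses of the pair have the above itinerary. So they lie in $\mathcal C$, contrary to Step~1. Hence the points of $\Lambda$ are generic and mutually equivalent.

\step{Step 3: the contradiction.}
Let $x\in\Lambda$. Suppose that $\sigma^ix\sim a$ for some $i$. Then, for every $j$, the addresses $\sigma^{i+j}x$ and $\sigma^js$ lie in a common inner sector, by Proposition~\ref{prop:aperiodic}. This would make $s$ bounded. So Lemma~\ref{lem:cycle} applies, and gives a branch $\varphi$ with $\varphi(g_y)=g_{\theta(y)}$ for all $y\in\Lambda$.

The points $\varphi^i(g_x(1))$ and $\varphi^i(g_{\theta(x)}(1))$ arise by applying the contractions $L_{B^\pm}$, so they stay bounded. By Lemma~\ref{lem:shrink}, their distance tends to zero. By \eqref{eq:strip}, the addresses $\theta^i(x)$ all begin with the same block once $i$ is large.

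If this block is $B^-$, then $s<\theta^i(x)$ for large $i$, and $\theta^i(x)\to(B^-)^\infty$. But $B^-s<s$ implies $(B^-)^\infty<s$, a contradiction. The case of $B^+$ is symmetric.
\end{proof}

\subsection*{Void addresses}
We can now prove the separation property needed for Theorem~\ref{thm:main}. The first step adapts the proof of \cite[Lemma 4.2]{R11}.

\begin{prop}\label{prop:separate}
Any two distinct void addresses $\xi$ and $\eta$ are separated by two ray pairs with different vertices.
\end{prop}
\begin{proof}
Finitely many sectors containing $a$ have a neighbourhood of $a$ in common. This neighbourhood meets a non-preperiodic ray, whose address then lies in all these sectors. By compactness, some $s^*\in\Sb$ lies in the closed arc of every sector containing $a$. Either $s^*$ is preperiodic or $s^*\sim a$. By Proposition~\ref{prop:void}, $s^*$ is exponentially bounded.

\step{Step 1: distinct void addresses are not equivalent.}
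Suppose that $\xi\sim\eta$. As long as their iterates are not equivalent to $\infty$, they lie in a common inner sector, so their images are distinct. Suppose that they eventually become equivalent to $\infty$. At the first such time one of them differs from $\infty$, and its image is a void address equivalent to $a$. This contradicts Proposition~\ref{prop:void}.

So, for every $j$, the closed interval $Y_j$ between $\sigma^j\xi$ and $\sigma^j\eta$ lies in an inner sector. By Lemma~\ref{lem:lift}, $s^*\notin\sigma(Y_j)$. The arc $\sigma(Y_j)$ has the same endpoints as $Y_{j+1}$, so either $\sigma(Y_j)=Y_{j+1}$ or $s^*\in Y_{j+1}$.

Pick a bounded address $y\in Y_0$. By induction, $Y_j$ contains $\sigma^jy$, or $\sigma^is^*$ for some $i<j$. Hence
\[ |\xi_j|\le1+\max(|y_j|,|s^*_0|,\dots,|s^*_{j-1}|). \]
So $\xi$ is exponentially bounded, a contradiction.

\step{Step 2: $a$ is adjacent to at most one vertex, and to no periodic vertex.}
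The second statement follows from Lemma~\ref{lem:adjacent} and Proposition~\ref{prop:aperiodic}. Suppose that $a$ is adjacent to $\beta_1\ne\beta_2$. Then $f^j(\beta_1)$ and $f^j(\beta_2)$ lie in the closure of an inner sector containing $a_j$, and $f$ is injective there. So they are distinct for all $j$.

For large $j$ they are periodic, and then $a_{j+n}\sim a_j$ for some $n\ge1$ by Lemma~\ref{lem:adjacent}. By Proposition~\ref{prop:aperiodic}, Lemma~\ref{lem:cycle} applies to $u=a_j$ and gives a contradiction.

\step{Step 3: conclusion.}
By Step~1, some ray pair separates $\xi$ from $\eta$. Suppose that all such pairs have the same vertex $\beta$. Then $\xi$ and $\eta$ are adjacent to $\beta$. Indeed, a ray pair with another vertex that separated one of them from $\beta$ would separate it from the other as well.

If $\xi$ is an infinite address, then $\sigma^{j+n}\xi\sim\sigma^j\xi$ for some $j$ and some $n\ge1$, by Lemma~\ref{lem:adjacent}. By Step~1 these two addresses are equal, so $\xi$ is preperiodic and not void. Thus $\xi$ is intermediate, and likewise $\eta$.

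Choose $j$ and $j'$ with $f^j(\xi)=a=f^{j'}(\eta)$. Both $f^j(\beta)$ and $f^{j'}(\beta)$ are adjacent to $a$. By Step~2 they are equal and not periodic, so $j=j'$. But by Lemma~\ref{lem:adjacent}, $f^j(\xi)$ and $f^j(\eta)$ lie on opposite sides of a ray pair. This is the desired contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

If $a$ escapes, then $I(f)$ is connected by \cite{R11}. If $a$ is preperiodic, then $I(f)$ is connected by \cite{J}. We may therefore make the assumptions of Section~\ref{sec:pairs}. Put $N:=\C\setminus I(f)$.

\begin{lem}\label{lem:continuum}
A continuum in $N$ contains at most one vertex.
\end{lem}
\begin{proof}
No compact subset of $N$ separates the plane, because escaping points are dense and each is joined to infinity within $I(f)$. By Janiszewski's theorem, two continua in $N$ therefore have connected intersection.

Moreover, $f$ is injective on every continuum $K\subset N$. Indeed, $f(K)\subset N$ omits $a$ and does not separate the plane, so $\log(z-a)$ has a continuous branch on $f(K)$.

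If the lemma fails, we can thus pass to a forward image and find a continuum in $N$ containing two distinct periodic vertices. Let $h$ be an iterate of $f$ that fixes both of them and the rays landing there. Let $Z$ be the intersection of all continua in $N$ that contain both vertices. Then $Z$ is itself such a continuum. Minimality gives $Z\subset h(Z)$. It also gives $(h|_Z)^{-1}(Z)=Z$, since $h|_Z$ is a homeomorphism onto its image. So $h(Z)=Z$.

As $h$ has no critical points, it is injective near $Z$. Conjugate $h$ by a conformal map from the complement of $Z$ to the exterior of the unit disc. By reflection, the resulting map extends to an orientation-preserving analytic diffeomorphism $\tilde h$ of the unit circle. A fixed ray landing on $Z$ corresponds to an invariant curve landing on the circle, so $\tilde h$ has a fixed point.

Since $\tilde h$ is not the identity, one of its fixed points attracts an adjacent arc of the circle. This fixed point is attracting or parabolic, so it also attracts an open set outside the circle. Hence the iterates of $h$ are bounded on some open set, contrary to $J(f)=\C$.
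\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $I(f)$ is disconnected. Then some closed set $A\subset N$ separates two escaping points. By Proposition~\ref{prop:rays}(a), it separates two rays $g_x$ and $g_{x'}$. Join a tail of $g_x$ to a tail of $g_{x'}$ by an arc $\gamma_0$, so as to form a simple curve $\gamma$ that tends to infinity in both directions.

By the Schoenflies theorem, there is a homeomorphism $\Phi$ of $\C$ with $\Phi(\gamma)=\R$ and $\Phi(\gamma_0)=[-1,1]$. For $n\ge2$, the part of $\Phi(A)$ in the closed disc $\{|z|\le n\}$ separates $-n$ from $n$ in this disc. So one of its components meets both the upper and the lower semicircle, and hence also $[-1,1]$. We obtain continua $K_n\subset A$ that meet $\gamma_0$ and contain points $p_n,q_n\to\infty$ on opposite sides of $\gamma$.

We assign a limit $\xi\in\Sb$ to the sequence $(p_n)$, passing to subsequences as needed. If $\re p_n$ is bounded from above, let $\xi:=\infty$. If $\re p_n\to+\infty$, we may assume that, for each of the countably many preperiodic rays, $p_n$ is eventually above it or eventually below it. Let $\xi$ be the resulting cut in the order of addresses. In both cases, every sector containing $\xi$ contains $p_n$ for large $n$. Define $\eta$ from $(q_n)$ in the same way. Then $\xi$ lies in one of the two closed arcs of $\Sb$ between $x$ and $x'$, and $\eta$ lies in the other.

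We claim that $\xi$ is void. Otherwise, let $\xi^{j,\pm}$ be obtained from $\xi$ by changing its $j$-th entry by $\pm1$. Choose $t$ so large that Proposition~\ref{prop:rays}(b) applies to all these addresses with some $\tau<t$, and that $\gamma_0\subset\{\re z<t-1\}$. Consider the two tails $g_{\xi^{j,\pm}}([t,\infty))$ and the straight segment joining their initial points. Together they separate $\gamma_0$ from $p_n$ for large $n$. So $K_n$, and hence $A$, meets this segment. By Proposition~\ref{prop:rays}(c), the segments shrink to $g_\xi(t)$ as $j\to\infty$. As $A$ is closed, it contains the escaping point $g_\xi(t)$, which is absurd.

Likewise $\eta$ is void. In particular neither address equals $x$ or $x'$, so $\xi\ne\eta$. By Proposition~\ref{prop:separate}, two ray pairs with different vertices separate $\xi$ from $\eta$. For large $n$ they both separate $p_n$ from $q_n$. Since $K_n$ contains no escaping points, it contains both vertices. This contradicts Lemma~\ref{lem:continuum}.
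\end{proof}

\end{document}
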